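\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\IMG}{IMG}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\Ex{\mathbb E}
\newcommand\En{\mathcal E}
\newcommand\Pol{\mathcal P}
\newcommand\Y{\mathcal Y}

\begin{document}
\title{The limits of amenability for groups acting on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  This note determines how far the amenability of groups generated by
  bounded automata extends. Over any alphabet of at least five letters,
  the group of automata of activity degree at most $d$ is amenable if
  and only if $d\le2$. This answers a question of Sidki in the negative.

  I also prove that the iterated monodromy group of every
  post-critically finite rational function is amenable, and construct
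  non-amenable contracting groups whose limit spaces have conformal
  dimension arbitrarily close to $2$.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
This note has two aims: to enlarge the class of groups acting on rooted
trees that are known to be amenable, and to show where such
enlargements must stop.

Here is a concrete instance. Take an alphabet $Z$ of more than $18^6$
letters, and for each even permutation $a$ of $Z$ define tree
automorphisms by
\[a_{-1}=a,\qquad a_t={\ll}a_t,a_{t-1},1,\dots,1{\gg}\quad(0\le t\le3).\]
The group they generate is not amenable (see Theorem~\ref{thm:main}),
although it has no non-abelian free subgroup and becomes amenable if
the generators $a_3$ are omitted.

\subsection{Amenability}
A finitely generated group is \emph{amenable} if it carries almost
invariant probability measures, or equivalently if its regular
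representation has almost invariant unit vectors. It has the weaker
\emph{Haagerup property} if some unitary representation has almost
invariant unit vectors and has all its matrix coefficients vanishing at
infinity. The non-amenable groups constructed below fail even this.

\subsection{Automata groups}
The main theorem of Bartholdi's note~\cite{B} asserts the amenability of
``monomial groups'', under a hypothesis on their derived subgroup. The
principal example is the iterated monodromy group of $z^2-1$, for which
a complete proof was given by Bartholdi and Vir\'ag~\cite{BV}. This has
since been extended in two directions.

The first is measured by Sidki's \emph{degree of activity}~\cite{S00},
for which monomial groups have degree $0$. Sidki proved that groups of
finite degree have no non-abelian free subgroup, and asked whether they
are all amenable~\cite{S04}. The answer is yes in degree $0$, by
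Bartholdi, Kaimanovich and Nekrashevych~\cite{BKN}, and in degrees $1$
and $2$, by Amir, Angel and Vir\'ag~\cite{AAV1,AAV2}. The last result
rests on the recurrence criterion of Juschenko, Nekrashevych and de la
Salle~\cite{JNS}, and recurrence fails in higher degree~\cite{AV}.

The second direction is that of \emph{contracting} groups, which have no
non-abelian free subgroup either~\cite{N10}; whether they are all
amenable is a well-known question. Matte Bon, Nekrashevych and
Zheng~\cite{MNZ} proved that a finitely generated contracting group is
amenable if its limit space has Ahlfors-regular conformal dimension less
than $2$. This covers the iterated monodromy groups of post-critically
finite rational functions whose Julia set is not the whole sphere.

\subsection{Notation}
Groups act on the left, and $[g,h]=ghg^{-1}h^{-1}$. Given a unitary
representation, a vector $\xi$, a set $\Omega$ of group elements and a
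finite subgroup $F$, we write
\[\mu_\xi(\Omega)=\sup_{g\in\Omega}\|g\xi-\xi\|,\qquad
P_F=\frac1{\#F}\sum_{g\in F}g,\qquad\|\xi\|_F=\|\xi-P_F\xi\|.\]
Thus $\mu_\xi$ is a length function on the group, $\|\cdot\|_F$ is a
seminorm that increases with $F$, and
$\|\xi\|_F\le\mu_\xi(F)\le2\|\xi\|_F$. If the groups $F_i$ commute with
each other, then $\|\xi\|_{\prod F_i}^2\le\sum\|\xi\|_{F_i}^2$. The
symbol $\Ex$ denotes an average for the uniform distribution.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Definitions and Statement of Results}

\subsection{Actions on rooted trees}
Let $X$ be a finite alphabet, and $W$ the automorphism group of the tree
$X^*$ of words. The \emph{section} $g_v$ of $g\in W$ at $v\in X^*$ is
defined by $g(vw)=g(v)g_v(w)$, and the \emph{label} of $g$ at $v$ is the
permutation of $X$ induced by $g_v$. A permutation of $X$ is viewed as
the automorphism that changes only the first letter.

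We write $v*g$ for the automorphism that maps $vw$ to $vg(w)$ and fixes
all other words. Two words are \emph{comparable} if one is a prefix of
the other. For an antichain $V\subset X^*$ and a subgroup $F\le W$ we
put $F^V=\prod_{v\in V}v*F$. The prefix of length $j$ of $u$ is written
$u_{\le j}$, the rest $u_{>j}$, and the $j$th letter $u_j$.

An \emph{automaton group} is a group generated by a finite subset of $W$
closed under taking sections. Let $\Pol_d(X)$ be the group of those
$g\in W$ that have finitely many distinct sections and satisfy
$\#\{v\in X^n:g_v\ne1\}=O(n^d)$. The main result is:

\begin{thm}\label{thm:main}
  Let $Z$ be a finite alphabet of at least five letters. Then
  $\Pol_d(Z)$ is amenable if and only if $d\le2$. In fact $\Pol_3(Z)$
  contains a finitely generated group without the Haagerup property.
\end{thm}

The ``if'' part is the theorem of~\cite{BKN,AAV1,AAV2}; the rest is new.
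I do not know whether $\Pol_3(Z)$ is amenable for $2\le\#Z\le4$, since
the proof uses that $\Alt(Z)$ is perfect.

The group in question is built as follows. Write
$Z=\{0,1,2,3,\dots\}$, and choose $r\ge1$ such that
\[m:=(\#Z)^r\text{ and }L:=18r\text{ satisfy }L<m^{1/6};\]
the value $r=24$ always works. Put $X=Z^r$, and let $A$ be the $r$-fold
iterated wreath product of $\Alt(Z)$, acting on $X$. Single out the
letter $o=0^r\in X$ and the set $Y=\{0^k10^{r-k-1}:0\le k<r\}\subset X$.
Define an injective endomorphism $\iota$ of $W$, and groups $A_t$ and
$G_d$, by
\begin{equation}\label{eq:G}
  \iota(g)=\prod_{j\ge0}\prod_{y\in Y}(o^jy)*g,\qquad
  A_t=\iota^{t+1}(A),\qquad G_d=\langle A_{-1},A_0,\dots,A_d\rangle.
\end{equation}
The sections of $\iota(g)$ on the first level are $\iota(g)$ at $o$,
$g$ at the letters of $Y$, and $1$ elsewhere. Hence $G_d$ is an
automaton group contained in $\Pol_d(X)$. Its labels lie in $A$, so it
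acts on $Z^*$ as a subgroup of $\Pol_d(Z)$. We shall see that $G=G_3$
does not have the Haagerup property. The example in the Introduction is
the case $r=1$.

\subsection{Groups and covering maps}
Let $f$ be a rational function of degree at least $2$ whose postcritical
set $P$ is finite, and put $M=\widehat\C\setminus P$. Loops in $M$ based
at $z$ act, by lifting, on the tree $\bigsqcup_nf^{-n}(z)$. The image of
$\pi_1(M,z)$ is the \emph{iterated monodromy group} $\IMG(f)$.

\begin{thm}\label{thm:img}
  For every post-critically finite rational function $f$, the group
  $\IMG(f)$ is amenable.
\end{thm}

The new case is that in which the Julia set is the whole sphere; the
proof does not distinguish it from the others.

\subsection{Contracting groups}
An automaton group is \emph{contracting with constant $\eta<1$} if, for
some word metric and some $C$, all its elements satisfy
$|g_x|\le\eta|g|+C$ for all $x\in X$. Its limit space then has
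Ahlfors-regular conformal dimension at most $\log\#X/\log(1/\eta)$;
see~\cite{N26}. By~\cite{MNZ} the group is therefore amenable if
$\eta^2\#X<1$. This is optimal up to a constant factor:

\begin{thm}\label{thm:contr}
  There is an absolute constant $K$ such that, for every even
  $\ell\ge2$, there is an automaton group on $K\ell^2$ letters that is
  contracting with constant $1/\ell$ and does not have the Haagerup
  property.

  In particular there are non-amenable contracting groups, of conformal
  dimension arbitrarily close to $2$.
\end{thm}

Conformal dimension exactly $2$ remains undecided in general.

\subsection{Suum cuique}
The recursion~\eqref{eq:G} comes from the ``mother groups''
of~\cite{BKN,AAV1}; for $r=1$, $G$ is a subgroup of the mother group of
degree $3$. Propositions~\ref{prop:one} and~\ref{prop:two} are
analogues, for arbitrary unitary representations, of resistance
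estimates in Schreier graphs such as those of Amir and Vir\'ag~\cite{AV}.
Lemma~\ref{lem:par}(a) is a crude form of a standard estimate on
products of projections; compare~\cite{Gao}. Controlling a large direct
power through few of its elements is a familiar device in constructions
of expanders~\cite{RSW,Kas}, and infinite subsets on which almost
invariant vectors stay almost invariant were studied by
Cornulier~\cite{Cor}. The proof of Theorem~\ref{thm:img} borrows product
vectors from~\cite{JM,JNS}, and the comparison of a group with its own
wreath decomposition from~\cite{BV,Kai}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs}
Theorems~\ref{thm:main} and~\ref{thm:contr} share one mechanism. If a
vector is almost invariant under $N$ commuting copies of some finite
groups, then a nearby vector is $\sqrt N$ times more invariant under one
of the copies. We repeat this deeper and deeper in the tree. The proof
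of Theorem~\ref{thm:contr} needs only the following lemma, and may be
read directly after it.

\begin{lem}\label{lem:par}
  Let $F_1,\dots,F_k\le W$ be finite groups, $k\le4$, and let $V$ be a
  finite antichain. In a unitary representation of a group containing
  all the $F_i^V$, put
  \[T_V=P_{F_1^V}\cdots P_{F_k^V}\cdots P_{F_1^V},\qquad
  \beta_V(\xi)=\max_i\|\xi\|_{F_i^V}.\]
  Then $T_V$ is a positive contraction, and for an absolute constant $C$:
  \begin{enumerate}
  \item[(a)] $C^{-1}\beta_V(\xi)^2\le\|\xi\|^2-\|T_V\xi\|^2\le C\beta_V(\xi)^2$.
  \item[(b)] If $V=V_0\sqcup\dots\sqcup V_{N-1}$, then for some $J<N$
    the vector $\xi'=T_{V_0\cup\dots\cup V_{J-1}}\xi$ satisfies
    $\|\xi-\xi'\|\le C\beta_V(\xi)$ and
    $\beta_{V_J}(\xi')\le C\beta_V(\xi)/\sqrt N$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Write $T_V=Q_l\cdots Q_1$ as a product of $l\le7$ projections, and put
  $\xi_i=Q_i\cdots Q_1\xi$. By Pythagoras,
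  $\|\xi\|^2-\|\xi_l\|^2=\sum_i\|\xi_i-\xi_{i-1}\|^2$. From
  $\xi-\xi_i=(\xi-Q_i\xi)+Q_i(\xi-\xi_{i-1})$ we get
  $\|\xi-\xi_i\|\le i\beta_V(\xi)$, whence the upper bound in (a). The
  lower bound follows from
  $\|\xi-Q_i\xi\|\le\|\xi-\xi_i\|\le\sum_j\|\xi_j-\xi_{j-1}\|$.

  Since $(1-t)^2\le1-t^2$ on $[0,1]$, every positive contraction $T$
  satisfies
  \begin{equation}\label{eq:pos}
    \|\xi-T\xi\|^2\le\|\xi\|^2-\|T\xi\|^2.
  \end{equation}
  Operators attached to disjoint subsets of $V$ commute, so
  $T_V=\prod_jT_{V_j}$. Apply these factors to $\xi$ one at a time. The
  squared norm drops in total by at most $C\beta_V(\xi)^2$, so some step
  $J$ lowers it by at most $C\beta_V(\xi)^2/N$. Now (b) follows from (a)
  and~\eqref{eq:pos}.
\end{proof}

We use Ore's theorem~\cite{Ore} that for $n\ge5$ every element of
$\Alt(n)$ is a commutator. The same then holds in direct products of
such groups.

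To disprove the Haagerup property it suffices to find $\epsilon>0$ such
that, in every unitary representation,
\begin{equation}\label{eq:goal}
  \parbox{0.82\textwidth}{every unit vector $\xi$ moved by at most
    $\epsilon$ by the generators satisfies $\mu_\xi(v*A)\le1$ for
    infinitely many $v\in X^*$.}
\end{equation}
Indeed the coefficient $\langle g\xi,\xi\rangle$ then has modulus at
least $1/2$ for infinitely many $g$.

\subsection{Cubic activity}
In this subsection $C$ denotes constants depending only on $\#Z$ and
$r$. Let $S$ be the stabilizer of $o$ in $A$. The group $A$ is
transitive on $X$, and every letter other than $o$ is in the $S$-orbit
of a letter of $Y$. Since $A$ is a product of $r$ subgroups that are
direct powers of $\Alt(Z)$, each of its elements is a product of $r$
commutators.

For $y=0^k10^{r-k-1}\in Y$, let $\sigma_y\in S$ apply the $3$-cycle
$(1\,2\,3)$ to the $Z$-letter following the prefix $0^k$. It fixes
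$Y\setminus\{y\}$, and $\sigma_y(y),\sigma_y^{-1}(y)$ are distinct
letters outside $Y$. The \emph{generators} of $G_d$ are the elements of
$A_{-1}\cup\dots\cup A_d$.

\begin{lem}\label{lem:words}
  \textup{(a)} Let $F\le W$, $f,f'\in F$, $j\ge0$ and
  $x\in X\setminus\{o\}$. Then $(o^jx)*[f,f']$ is a word of length at
  most $18$ in $\iota(F)\cup(o^j*S)$.

  \textup{(b)} If $d\ge0$ and $g$ is a generator of $G_d$, then $v*g$ is
  a word of length at most $L^{|v|}$ in the generators of $G_d$.
\end{lem}
\begin{proof}
  (a) For $y\in Y$ and $\sigma=o^j*\sigma_y$ we have
  \begin{align*}
    [\iota(f),\sigma]&=(o^jy*f)\,(o^j\sigma_y(y)*f^{-1}),\\
    [\iota(f'),\sigma^{-1}]&=(o^jy*f')\,(o^j\sigma_y^{-1}(y)*f'^{-1}).
  \end{align*}
  The commutator of these two elements is $o^jy*[f,f']$, and has length
  at most $16$. Conjugate it by an element of $o^j*S$.

  (b) Put $\sigma=\prod_y\sigma_y$, which fixes $o$ and moves $Y$ off
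  itself. Then
  $[\iota(f),\sigma\iota(f')\sigma^{-1}]=o*[\iota(f),\iota(f')]$.
  Conjugating by $A$, we see that $x*[g,g']$ has length at most $10$ for
  all $x\in X$ and $g,g'\in A_t$ with $0\le t\le d$. For $t=-1$ the
  length is at most $18$, by the proof of (a) with $F=A$ and $j=0$,
  conjugating at the end by $A$. So $x*g$ has length at most $L$ for
  every generator $g$, and we conclude by induction on $|v|$.
\end{proof}

From now on we work in a unitary representation of $G=G_3$. Since
$v*G\le G$, whatever we prove may also be applied to its composition
with $g\mapsto v*g$. Put
\[\epsilon_d^v(\xi)=\max_{t\le d}\mu_\xi(v*A_t),\qquad
\epsilon_d=\epsilon_d^\emptyset.\]
The map $\iota$ sends generators of $G_d$ to generators of $G_{d+1}$,
and $\iota(A_t^{X^i})$ is the product of the $m^i$ commuting groups
$\iota(v*A_t)$. Lemma~\ref{lem:words}(b) therefore gives
\begin{equation}\label{eq:level}
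  \|\xi\|_{\iota(A_t^{X^i})}\le(L\sqrt m)^i\,\epsilon_{d+1}(\xi)
  \qquad(t\le d,\ 0\le d\le2).
\end{equation}

Say that $g\in W$ lies \emph{along} $u\in X^n$ if its labels belong to
$A$ at the proper prefixes of $u$, and are trivial at all other
vertices. Let $R_n\subset G$ be the set of elements lying along some
word of length $n$; these sets increase with $n$. If $g$ lies along $u$
and $g'$ along $g(u)$, then $g'g$ lies along $u$. The elements along $u$
that map $u$ to $w$ are exactly the products
\begin{equation}\label{eq:transport}
  g_{n-1}\cdots g_1g_0,\qquad g_j=w_{\le j}*a_j,\quad a_j\in A,\quad
  a_j(u_{j+1})=w_{j+1}.
\end{equation}
Our first goal is to bound $\mu_\xi(R_n)$.

For a word $u$, let $\partial u$ be the antichain of the words
$u_{\le i}x$ with $i<|u|$ and $x\ne u_{i+1}$. Given a finite group
$F\le G_2$, put $\Pi_u=P_{F^{\partial u}}$. These projections decrease
as $u$ is prolonged, and $\Pi_u$ commutes with $u*G$. Moreover,
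\begin{equation}\label{eq:cov}
  g\Pi_ug^{-1}=\Pi_{g(u)}\qquad\text{if $g\in p*A$ with $p$ comparable to $u$},
\end{equation}
because $g$ then maps $\partial u$ to $\partial g(u)$ with trivial
sections. For $u\in X^n$ put
\[E_{u,j}=\Pi_{u_{\le j}}-\Pi_{u_{\le j+1}}\quad(0\le j<n),\qquad
E_{u,n}=\Pi_u.\]
These are mutually orthogonal projections with sum $1$.

\begin{lem}\label{lem:iso}
  Suppose every element of $F$ is a product of $c$ commutators in $F$.
  Write $\Pi=\Pi_{o^n}$, $E_j=E_{o^n,j}$ and $S_j=o^j*S$. Then $\Pi$
  commutes with $\iota(F)$, and
  \begin{align*}
    \|\xi-\Pi\xi\|&\le Cc\Big(\|\xi-\Pi\xi\|_{\iota(F)}
    +\Big(\sum_{j<n}\|E_j\xi\|_{S_j}^2\Big)^{1/2}\Big)\\
    &\le Cc\big(\|\xi-\Pi\xi\|_{\iota(F)}+\mu_\xi(R_n)\big).
  \end{align*}
\end{lem}
\begin{proof}
  The groups $\iota(F)$ and $\Sigma=\prod_{j<n}S_j\subset R_n$ normalize
  every $F^{\partial(o^i)}$, so they commute with the $E_j$. For $j<n$,
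  the vector $\eta=E_j\xi$ is orthogonal to the vectors invariant under
  $F_j=\prod_{x\ne o}(o^jx)*F$. By Lemma~\ref{lem:words}(a),
  \[\|\eta\|=\|\eta\|_{F_j}\le\mu_\eta(F_j)\le
  36mc\,\big(\|\eta\|_{\iota(F)}+\|\eta\|_{S_j}\big).\]
  Taking the $\ell^2$-norm over $j<n$ gives the first inequality. For
  the second, note that $\sum_j\|E_j\xi\|_{S_j}^2\le
  \sum_j\|E_j\xi\|_\Sigma^2\le\|\xi\|_\Sigma^2$.
\end{proof}

\begin{prop}\label{prop:one}
  For all $n\ge1$ and all $\xi$ we have
  $\mu_\xi(R_n)\le Cn^{2/3}\epsilon_1(\xi)$.
\end{prop}
\begin{proof}
  Write $\epsilon=\epsilon_1(\xi)$. Let $s\ge1$ be an integer to be
  chosen later, and let $F=A^{X^0}A^{X^1}\cdots A^{X^{s-1}}\le G_0$ be
  the group of automorphisms with labels in $A$ on the levels less than
  $s$ and trivial labels elsewhere. We may take $c=rs$ in
  Lemma~\ref{lem:iso}, and~\eqref{eq:level} gives
  $\|\xi\|_{\iota(F)}\le(L\sqrt m)^s\epsilon$. Let $w\in X^n$ be
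  uniformly random, and put
  \[Q^2=\Ex\|\xi-\Pi_w\xi\|^2=\sum_{j<n}\Ex\|E_{w,j}\xi\|^2,\qquad
  \delta_j^2=\Ex\|\Pi_{w_{\le j}}\xi\|_{w_{\le j}*A}^2,\qquad
  D=\sum_{j<n}\delta_j.\]

  \emph{Step 1: a bound for $D$.} If $j<s$, then
  $\delta_j\le L^j\epsilon$ by Lemma~\ref{lem:words}(b), since $\Pi_v$
  commutes with $v*A$. Suppose $s\le j<n$, and fix $p\in X^{j-s}$. For
  $v\in pX^s$ put
  \[N_v=(1-P_{v*A})\prod_{v'\in pX^s\setminus\{v\}}P_{v'*A}.\]
  These are mutually orthogonal projections commuting with $\Pi_p$. Each
  group $v'*A$ in the product is contained in $F^{\partial v}$, so
  $(1-P_{v*A})\Pi_v\le N_v\Pi_p$. If $v$ begins with $px$ and $x'\ne x$,
  then $v*A\le F^{\partial(px')}$, so $N_v\Pi_p\le\Pi_p-\Pi_{px'}$.
  Hence
  \[\sum_{v\in pxX^{s-1}}\|\Pi_v\xi\|_{v*A}^2\le\|(\Pi_p-\Pi_{px'})\xi\|^2.\]
  Let $x\mapsto x'$ be a permutation of $X$ without fixed points, sum
  over $x$, and average over $p$. This yields
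  $\delta_j^2\le m^{1-s}\,\Ex\|E_{w,j-s}\xi\|^2$. By Cauchy--Schwarz,
  \begin{equation}\label{eq:D}
    D\le L^s\epsilon+(nm^{1-s})^{1/2}Q.
  \end{equation}

  \emph{Step 2: moving a fixed word to a random one.} Fix $u\in X^n$,
  and for each $w$ make any choice of $g_0,\dots,g_{n-1}$ as
  in~\eqref{eq:transport}. Put $g_n=1$, $\gamma_j=g_j\cdots g_0$, and
  $u^i=w_{\le i}u_{>i}$, with $u^{n+1}=u^n=w$. By~\eqref{eq:cov} we have
  $g_iE_{u^i,j}=E_{u^{i+1},j}\,g_i$, and clearly
  $E_{u^{j+1},j}=E_{w,j}$. So we may define, for $0\le j\le n$,
  \[\zeta_j=\gamma_jE_{u,j}\xi-E_{w,j}\xi=E_{w,j}(\gamma_j-1)\xi.\]
  Expanding $\gamma_j-1=\sum_{i\le j}g_j\cdots g_{i+1}(g_i-1)$, we get
  \[\zeta_j=\sum_{i\le j}g_j\cdots g_{i+1}\,E_{u^{i+1},j}\,(g_i-1)\,\Pi_{w_{\le i}}\xi.\]
  The last projection could be inserted because it commutes with $g_i$
  and dominates $E_{u^{i+1},j}$ for $j\ge i$. For fixed $i$, the
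  projections $E_{u^{i+1},j}$ are mutually orthogonal. Minkowski's
  inequality therefore gives
  \begin{equation}\label{eq:zeta}
    \Big(\Ex\sum_{j\le n}\|\zeta_j\|^2\Big)^{1/2}\le
    \sum_{i<n}\Big(\Ex\|(g_i-1)\Pi_{w_{\le i}}\xi\|^2\Big)^{1/2}\le2D.
  \end{equation}
  Since $\|E_{u,j}\xi\|$ and $\|E_{w,j}\xi\|$ differ by at most
  $\|\zeta_j\|$, it follows that
  \begin{equation}\label{eq:Q}
    \big|\,\|\xi-\Pi_u\xi\|-Q\,\big|\le2D\qquad\text{for all }u\in X^n.
  \end{equation}

  \emph{Step 3: a bound for $Q$.} Take $u=o^n$ and $j<n$. The group
  $S'_j=\gamma_jS_j\gamma_j^{-1}$ is the stabilizer of $w_{\le j+1}$ in
  $w_{\le j}*A$. By~\eqref{eq:cov} it commutes with $E_{w,j}$, so
  \[\|E_{u,j}\xi\|_{S_j}=\|\gamma_jE_{u,j}\xi\|_{S'_j}
  \le\|\zeta_j\|+\|E_{w,j}\xi\|_{S'_j}
  \le\|\zeta_j\|+\|\Pi_{w_{\le j}}\xi\|_{w_{\le j}*A}.\]
  With~\eqref{eq:zeta} this gives
  $(\sum_{j<n}\|E_{u,j}\xi\|_{S_j}^2)^{1/2}\le3D$. By
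  Lemma~\ref{lem:iso} and~\eqref{eq:Q},
  \[Q\le C_0s\big((L\sqrt m)^s\epsilon+D\big),\]
  where $C_0\ge1$ does not depend on $s$ or $n$. Now let $s$ be the
  least positive integer with $C_0s(nm^{1-s})^{1/2}\le1/2$.
  Then~\eqref{eq:D} yields $Q+D\le Cs(L\sqrt m)^s\epsilon$. By
  minimality, $m^s\le Cns^2$ and $s\le C\log(2n)$. Since $L\sqrt m$ is a
  power of $m$ with exponent strictly less than $2/3$, we obtain
  $Q+D\le Cn^{2/3}\epsilon$.

  \emph{Step 4: conclusion.} For arbitrary $u$ we have
  \[\gamma_n\xi-\xi=\zeta_n+\gamma_n(\xi-\Pi_u\xi)-(\xi-\Pi_w\xi),\]
  so $\Ex\,\mu_\xi(\gamma_n)\le4D+2Q$ by~\eqref{eq:zeta}
  and~\eqref{eq:Q}. Let now $g\in R_n$ lie along $u$. For each $w$,
  choose $\gamma$ along $g(u)$ mapping $g(u)$ to $w$. Then $\gamma g$
  lies along $u$ and maps $u$ to $w$. The estimate applies to both
  $\gamma$ and $\gamma g$, whence $\mu_\xi(g)\le8D+4Q$.
\end{proof}

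Each further degree of activity improves this bound. What matters in the
next one is that $4/9<1/2$.

\begin{prop}\label{prop:two}
  For all $n\ge1$ and all $\xi$ we have
  $\mu_\xi(R_n)\le Cn^{4/9}\epsilon_2(\xi)$.
\end{prop}
\begin{proof}
  Write $\epsilon=\epsilon_2(\xi)$. Let $k=m^s$ be the least power of
  $m$ with $k\ge n^{2/3}$, and put $V=\partial(o^k)X^s$, so that
  $\#V\ge k^2$. For $t\le1$ apply Lemma~\ref{lem:iso} to $F=A_t^{X^s}$
  and the word $o^k$, with $c=r$. Using~\eqref{eq:level} and
  Proposition~\ref{prop:one}, we find
  $\|\xi\|_{A_t^V}\le Ck^{2/3}\epsilon$.

  Apply Lemma~\ref{lem:par}(b) to $A_{-1},A_0,A_1$ and the partition of
  $V$ into points. It gives $v\in V$ and $\xi'$ with
  \[\|\xi-\xi'\|\le Ck^{2/3}\epsilon,\qquad
  \epsilon_1^v(\xi')\le Ck^{-1/3}\epsilon.\]
  Proposition~\ref{prop:one}, applied at the vertex $v$, now shows
  \[\mu_\xi(v*R_n)\le2\|\xi-\xi'\|+Cn^{2/3}k^{-1/3}\epsilon\le Ck^{2/3}\epsilon.\]
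  Every $g\in R_n$ can be written $g'\,(p*g'')$ with $g'\in R_{|v|}$,
  $|p|=|v|$ and $g''\in R_n$; and $p*g''$ is conjugate to $v*g''$ by an
  element of $R_{|v|}$. Since $|v|\le2k$, Proposition~\ref{prop:one}
  gives $\mu_\xi(g)\le Ck^{2/3}\epsilon\le Cn^{4/9}\epsilon$.
\end{proof}

In degree $3$ we descend the tree in infinitely many steps. Each step
improves the invariance under $G_2$, at the price of some of the norm of
the vector. The point of the next lemma is that this loss is paid for by
a gain of invariance under $A_3$.

\begin{lem}\label{lem:step}
  Let $\|\xi\|\le1$ and $n\ge1$. Put $\tau=\|\xi\|_{A_3}$ and
  $\rho=n^{4/9}\epsilon_2(\xi)+n^{-1/2}$. Then there are a non-empty
  word $v$, a number $\tilde\tau\in[0,\tau]$, and a positive contraction
  $T$ coming from the group algebra of $G^{\partial v}$, such that
  $\xi'=T\xi$ satisfies
  \[\epsilon_2^v(\xi')\le Cn^{-1/2},\qquad
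  \|\xi'\|_{v*A_3}\le\tilde\tau+C\rho,\qquad
  \|\xi\|^2-\|\xi'\|^2\le C(\tau^2-\tilde\tau^2+\rho^2).\]
\end{lem}
\begin{proof}
  Apply Lemma~\ref{lem:par}(b) with
  $(F_1,\dots,F_4)=(A_2,A_1,A_0,A_{-1})$ and $V_j=\{o^jx:x\ne o\}$ for
  $j<n$, using only that $\beta_V(\xi)\le1$. We obtain $J<n$ such that
  $T=T_{\partial(o^J)}$ and $\xi'=T\xi$ satisfy
  $\beta_{V_J}(\xi')\le Cn^{-1/2}$. Pick any $v\in V_J$; the first
  inequality then holds.

  Let $\Pi$ be the projection onto the vectors invariant under
  $A_2^{\partial(o^J)}$. It commutes with $A_3$, so
  $\tilde\tau=\|\Pi\xi\|_{A_3}$ satisfies
  $\|\xi-\Pi\xi\|_{A_3}^2=\tau^2-\tilde\tau^2$. By
  Proposition~\ref{prop:two} we have $\mu_\xi(R_n)\le C\rho$.
  Lemma~\ref{lem:iso}, applied to $F=A_t$ and the word $o^J$, gives
  \[\|\xi\|_{A_t^{\partial(o^J)}}\le
  \begin{cases}C\rho&\text{if }t\le1,\\
    C\big((\tau^2-\tilde\tau^2)^{1/2}+\rho\big)&\text{if }t=2.\end{cases}\]
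  The third inequality follows by Lemma~\ref{lem:par}(a).

  For $f\in A_2$, the elements $\iota(f)$ and $o^J*\iota(f)$ act in the
  same way on the range of $\Pi$. Since $T=T\Pi$ commutes with $o^J*G$,
  we get $\|\xi'\|_{o^J*A_3}\le\tilde\tau$. Next, $o^J*\iota(f)$ and
  $o^{J+1}*\iota(f)$ differ by an element of $A_2^{V_J}$, which moves
  $\xi'$ by at most $Cn^{-1/2}$. Averaging over $f$, we get
  $\|\xi'\|_{o^{J+1}*A_3}\le\tilde\tau+Cn^{-1/2}$. Finally, some
  $h\in o^J*A\subset R_n$ conjugates $o^{J+1}*A_3$ to $v*A_3$, and
  $\|h\xi'-\xi'\|=\|T(h\xi-\xi)\|\le C\rho$. This proves the second
  inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  We verify~\eqref{eq:goal} for $G$. Let $N$ be a large integer, put
  $\kappa=N^{-1/18}$ and $n_i=2^iN$, and let $\xi$ be a unit vector with
  $\epsilon_3(\xi)\le N^{-1/2}$. Start from $v_0=\emptyset$ and
  $\xi_0=\xi$. Given $v_i$ and $\xi_i$, apply Lemma~\ref{lem:step} at
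  the vertex $v_i$ to $\xi_i$ and $n_i$. Call the resulting data
  $\tau_i,\tilde\tau_i,\rho_i,T_i,v$, and set $v_{i+1}=v_iv$ and
  $\xi_{i+1}=T_i\xi_i$.

  For all $i$ we have $\epsilon_2^{v_i}(\xi_i)\le Cn_i^{-1/2}$. Hence
  $\rho_i\le Cn_i^{-1/18}$ and $\sum_i\rho_i\le C\kappa$. From
  $\tau_0\le\kappa$, $\tilde\tau_i\le\tau_i$ and
  $\tau_{i+1}\le\tilde\tau_i+C\rho_i$ we deduce $\tau_i\le C\kappa$ and,
  by telescoping, $\sum_i(\tau_i-\tilde\tau_i)\le C\kappa$. Therefore
  \[\|\xi\|^2-\|\xi_i\|^2\le C\sum_j(\tau_j^2-\tilde\tau_j^2+\rho_j^2)\le C\kappa^2.\]
  The $T_j$ come from disjoint subtrees, so they commute and their
  products are positive contractions. By~\eqref{eq:pos} we get
  $\|\xi-\xi_i\|\le C\kappa$, and so
  \[\mu_\xi(v_i*A)\le2\|\xi-\xi_i\|+\epsilon_2^{v_i}(\xi_i)\le C\kappa
  \qquad\text{for all }i.\]
  The $v_i$ are distinct and $C$ does not depend on $N$,
  so~\eqref{eq:goal} holds when $N$ is large enough.
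\end{proof}

\subsection{Rational functions}
Here we minimize a conformally invariant energy. Pushing forward by $f$
preserves the energy, but produces tensor products; and a tensor product
of many slowly varying factors can be nearly minimizing only if it is
nearly constant.

\begin{proof}[Proof of Theorem~\ref{thm:img}]
  We may assume $\infty\in P$, so that $M\subset\C$. Call a covering
  $\Y\to M$ with countable fibres \emph{admissible} if every loop that
  has a closed lift to $\Y$ acts trivially on the tree of preimages of
  its base point. A \emph{field} is a smooth section $u$, of norm $1$
  everywhere, of the flat bundle of real Hilbert spaces $\ell^2(\Y_z)$,
  for some admissible $\Y$. Its \emph{energy} is $\En(u)=\int_M|du|^2$.
  Let $\En_0$ be the infimum of the energies of all fields.

  \emph{Step 1: $\En_0$ is finite.} Let $\Y$ be the Galois covering with
  group $\IMG(f)$. Near a puncture use a local coordinate
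  $e^{2\pi i(\theta+i\rho)}$ with $\rho>1$, and choose a component of
  $\Y$ over the punctured disc. If it has finite degree, take its
  normalized indicator function, which has energy $0$. Otherwise its
  fibres are the sets $\theta+\Z$, and we normalize the function
  $t\mapsto e^{-t^2/\rho^2}$ on them. Then $|du|=O(1/\rho)$, so the
  energy is finite. Cover the rest of $M$ by finitely many discs
  carrying constant non-negative unit sections, glue by a partition of
  unity, and normalize. All the pieces are non-negative, so no
  cancellation occurs.

  \emph{Step 2: pushing forward.} Let $u$ be a field on $\Y$, and put
  $k=\deg f^n$. Let $\Y^n$ be the covering whose fibre over $z$ consists
  of the sequences $(y_1,\dots,y_k)$ of points of $\Y$ whose projections
  enumerate $f^{-n}(z)$. If a loop has a closed lift to $\Y^n$, then its
  $k$ lifts under $f^n$ are loops with closed lifts to $\Y$. Hence
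  $\Y^n$ is admissible. Define a field on it by
  $u^n(y_1,\dots,y_k)=(k!)^{-1/2}\prod_iu(y_i)$.

  Over a disc with inverse branches $\phi_1,\dots,\phi_k$ of $f^n$, the
  field $u^n$ is the tensor product of a constant unit vector and the
  maps $u_i=u\circ\phi_i$. These have real unit vectors as values, so
  $\langle du_i,u_i\rangle=0$ and $|du^n|^2=\sum_i|du_i|^2$. By
  conformal invariance, $\En(u^n)=\En(u)$.

  \emph{Step 3: flattening.} I claim that for every disc $B$ with
  closure in $M$ and every $\epsilon>0$ there is $\delta>0$ with the
  following property: if $\En(u)\le\En_0+\delta$, then for all large $n$
  the field $u^n$ is within $\epsilon$ of a constant in $L^2(B)$.

  Take discs $B\Subset B'\Subset B''\Subset M$ and $\delta\le1/4$. Below,
  $C$ depends only on these discs and on $\En_0$, while the constants in
  $O(\cdot)$ may also depend on $u$ and $\delta$, but not on $n$. Choose
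  a neighbourhood $\Omega$ of $P$ on which $u$ has energy at most
  $\delta$. Let $I$ be the set of $i$ with
  $\phi_i(B')\not\subset\Omega$, and put
  \[U=\bigotimes_{i\in I}u_i,\qquad U'=\bigotimes_{i\notin I}u_i.\]
  The images of the branches are disjoint, so
  $\int_{B'}|dU'|^2\le\delta$.

  The map $f$ has no rotation domain, and all branches of $f^{-n}$ are
  defined on a fixed neighbourhood of $\overline{B''}$. By the Shrinking
  Lemma~\cite{LM}, the spherical diameters of the $\phi_i(B'')$
  therefore tend to $0$, uniformly in $i$, as $n\to\infty$. So for large
  $n$ the sets $\phi_i(B'')$ with $i\in I$ lie in a fixed compact subset
  of $M$. Put $r_i=\sup_{B'}|\phi_i'|$. By the mean value inequality,
  $r_i^2$ is at most $C$ times the area of $\phi_i(B'')$. Hence
  $\max_Ir_i\to0$ and $\sum_Ir_i^2=O(1)$, and consequently
  $\sum_Ir_i^3\to0$.

  Fix $z_0\in B$, and put
  $\Phi_i(z)=\langle u_i(z),u_i(z_0)\rangle$ and
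  $\Phi=\prod_I\Phi_i=\langle U,U(z_0)\rangle$. For $i\in I$ we have
  $|du_i|=O(r_i)$ and $\|u_i-u_i(z_0)\|=O(r_i)$ on $B'$. Since $\phi_i$
  is holomorphic, we also have $\|\Delta u_i\|=O(r_i^2)$. Using
  $\langle du_i,u_i\rangle=0$ and
  $\langle\Delta u_i,u_i\rangle=-|du_i|^2$, we find
  \[\Phi_i=1-O(r_i^2),\qquad\nabla\Phi_i=O(r_i^2),\qquad
  \Delta\Phi_i=-|du_i|^2+O(r_i^3).\]
  Summing over $I$ gives $\Delta\log\Phi=-|dU|^2+o(1)$. As
  $0<\Phi\le1$, this implies
  \begin{equation}\label{eq:tension}
    \Delta\Phi+|dU|^2\Phi=|\nabla\Phi|^2/\Phi+o(1)\ge|\nabla\Phi|^2+o(1),
  \end{equation}
  uniformly in $z\in B'$ and $z_0\in B$.

  Now fix a smooth $\chi\colon B'\to[0,1]$ of compact support and equal
  to $1$ on $B$. For $0<t\le1/2$, let $U_t$ be the normalization of
  $U+t\chi U(z_0)$. Replacing the factor $U$ of $u^n$ by $U_t$ over $B'$
  gives another field, whose energy is at least $\En_0$. Using
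  $|d(V/\|V\|)|\le|dV|/\|V\|$ and integrating by parts, we get
  \[-\delta\le\int_{B'}|dU_t|^2-\int_{B'}|dU|^2\le
  -2t\int_{B'}\chi\,(\Delta\Phi+|dU|^2\Phi)+Ct^2.\]
  Take $t=\sqrt\delta$. With~\eqref{eq:tension} this gives
  $\int_B|\nabla\Phi|^2\le C\sqrt\delta$, for all $z_0\in B$ and all
  large $n$.

  Expand $U=\sum_j\psi_jc_j$ in an orthonormal basis of Neumann
  eigenfunctions $\psi_j$ of $B$, with eigenvalues
  $0=\lambda_0<\lambda_1\le\cdots$ and vector coefficients $c_j$.
  Integrating the last inequality over $z_0$ gives
  $\sum_{j,l}\lambda_j\langle c_j,c_l\rangle^2\le C\sqrt\delta$, so
  $\|c_j\|^2\le C\delta^{1/4}$ for $j\ge1$. We also have
  $\sum_j\lambda_j\|c_j\|^2\le\En_0+1$. Hence, for every $l\ge1$,
  \[\sum_{j\ge1}\|c_j\|^2\le Cl\delta^{1/4}+(\En_0+1)/\lambda_l,\]
  which is as small as we wish if $l$ is large and then $\delta$ is
  small. So $U$ is close to a constant in $L^2(B)$. The same holds for
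  $U'$, by the Poincar\'e inequality, and the claim follows.

  \emph{Step 4: conclusion.} Cover each of finitely many loops
  generating $\pi_1(M,z)$ by a chain of overlapping discs, which begins
  and ends with the same disc $B_0\ni z$. By Step 3 there are fields
  $u^n$ that are arbitrarily close to constants on all these discs at
  once. The constants on consecutive discs are then close to each other.
  So the constant $c\in\ell^2(\Y^n_z)$ on $B_0$ has norm close to $1$,
  and is almost invariant under the generators. Since $\Y^n$ is
  admissible, there is a $\pi_1(M,z)$-equivariant map
  $\Y^n_z\to\IMG(f)$. The image of $c^2/\|c\|^2$ under this map is an
  almost invariant probability measure on $\IMG(f)$.
\end{proof}

\subsection{Contracting groups}
In this subsection $C$ denotes absolute constants, and the letters $X$
and $A$ are given a new meaning.

\begin{proof}[Proof of Theorem~\ref{thm:contr}]
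  Let $N\ge4$ be even, and let $X=(\Z/3\ell)\times\{1,\dots,N\}$, cut
  into \emph{slices} $X_i=\{i\}\times\{1,\dots,N\}$. Put
  \[A=\prod_{i\text{ even}}\Alt(X_i\cup X_{i+1}),\qquad
  A'=\prod_{i\text{ odd}}\Alt(X_i\cup X_{i+1}).\]
  For $(a,a')\in A\times A'$, let $b$ be the automorphism that fixes the
  first level and has sections $b$ on $X_0$, $a$ on $X_\ell$, $a'$ on
  $X_{2\ell}$, and $1$ elsewhere. These elements form a group
  $B\cong A\times A'$. Let $H$ be the automaton group generated by
  $A\cup A'\cup B$, with the corresponding word metric.

  Follow a letter $x$ as the generators in a word for $g\in H$ act on
  it. Each generator moves it by at most one slice, and the section
  $g_x$ receives factors only while the letter lies in $X_0$, $X_\ell$
  or $X_{2\ell}$. Consecutive factors from the same slice multiply to a
  single generator, and passing from one of these three slices to
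  another takes at least $\ell$ steps. So $|g_x|\le|g|/\ell+1$.

  Let $F$ be one of $B,A,A'$, and let $X_i$ be the slice on which $B$
  has its sections in $F$. For $f\in F$ and $U\subset X$ write
  $f^U=\prod_{x\in U}x*f$. Given $U\subset X_i$, choose $\sigma\in A$
  fixing $U$ pointwise and sending the rest of
  $X_0\cup X_\ell\cup X_{2\ell}$ into odd slices. Then
  $[b,\sigma b'\sigma^{-1}]=\prod_{x\in U}x*[b_x,b'_x]$ for $b,b'\in B$.
  By Ore's theorem, $|f^U|\le8$ for all $f\in F$.

  Let $V$ be the union of the even slices. Swapping adjacent slices in
  pairs, first within $A$ and then within $A'$, gives an element
  $\theta$ of length at most $2$ and order $3\ell/2$ that permutes the
  even slices cyclically. For any $U\subset V$ we can then write
  $f^U=f^{U_1}\theta f^{U_2}\theta\cdots f^{U_{3\ell/2}}\theta$ with all
  $U_j\subset X_i$. Thus $|f^U|\le15\ell$. In particular $x*H\le H$ for
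  all $x\in V$.

  Consider a unitary representation of $H$, and a vector $\xi$ moved by
  at most $\epsilon$ by the generators. Order $V$, and put
  $E_x=(1-P_{x*F})\prod_{x'<x}P_{x'*F}$. These are mutually orthogonal
  projections that commute with $F^V$ and add up to $1-P_{F^V}$. For
  $\eta=E_x\xi$, and uniformly random $f\in F$ and $U\subset V$, we have
  \[2\|\eta\|^2=\Ex\|(x*f)\eta-\eta\|^2
  =\Ex\|f^{U\cup\{x\}}\eta-f^{U\setminus\{x\}}\eta\|^2
  \le4\,\Ex\|f^U\eta-\eta\|^2.\]
  Summing over $x$ gives $\|\xi\|_{F^V}^2\le2(15\ell\epsilon)^2$.

  By Lemma~\ref{lem:par}(b) there are $x\in V$ and $\xi'$ such that
  $\|\xi-\xi'\|\le C\ell\epsilon$, and such that the generators of $x*H$
  move $\xi'$ by at most $C\ell\epsilon/\sqrt{\ell N}$. Take
  $N=K_0\ell$, where $K_0$ is an absolute constant large enough to make
  this at most $\epsilon/2$. Then $\#X=3K_0\ell^2$.

  Repeating the argument in the subtree at $x$, and so on, we obtain
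  words $v_i$ of length $i$ and vectors $\xi_i$ with
  $\|\xi-\xi_i\|\le2C\ell\epsilon$ and
  $\mu_{\xi_i}(v_i*A)\le2^{-i}\epsilon$. Hence
  $\mu_\xi(v_i*A)\le(4C\ell+1)\epsilon$ for all $i$,
  and~\eqref{eq:goal} holds for $\epsilon$ small enough.

  Finally, the limit space of $H$ has conformal dimension at most
  $2+\log(3K_0)/\log\ell$, and at least $2$ by~\cite{MNZ}.
\end{proof}

\begin{thebibliography}{AAV21}

\bibitem[AAV13]{AAV1}
G.~Amir, O.~Angel, and B.~Vir\'ag, \emph{Amenability of linear-activity
  automaton groups}, J. Eur. Math. Soc. \textbf{15} (2013), 705--730.

\bibitem[AAV21]{AAV2}
G.~Amir, O.~Angel, and B.~Vir\'ag, \emph{Amenability of quadratic
  automaton groups}, arXiv:2111.15206.

\bibitem[AV14]{AV}
G.~Amir and B.~Vir\'ag, \emph{Positive speed for high-degree automaton
  groups}, Groups Geom. Dyn. \textbf{8} (2014), 23--38.

\bibitem[Bar02]{B}
L.~Bartholdi, \emph{Amenability of groups acting on trees},
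arXiv:math/0204076.

\bibitem[BKN10]{BKN}
L.~Bartholdi, V.~A. Kaimanovich, and V.~Nekrashevych, \emph{On
  amenability of automata groups}, Duke Math. J. \textbf{154} (2010),
575--598.

\bibitem[BV05]{BV}
L.~Bartholdi and B.~Vir\'ag, \emph{Amenability via random walks}, Duke
Math. J. \textbf{130} (2005), 39--56.

\bibitem[Cor06]{Cor}
Y.~de~Cornulier, \emph{Relative Kazhdan property}, Ann. Sci. \'Ecole
Norm. Sup. \textbf{39} (2006), 301--333.

\bibitem[Gao15]{Gao}
J.~Gao, \emph{Quantum union bounds for sequential projective
  measurements}, Phys. Rev. A \textbf{92} (2015), 052331.

\bibitem[JM13]{JM}
K.~Juschenko and N.~Monod, \emph{Cantor systems, piecewise translations
  and simple amenable groups}, Ann. of Math. \textbf{178} (2013),
775--787.

\bibitem[JNS16]{JNS}
K.~Juschenko, V.~Nekrashevych, and M.~de~la Salle, \emph{Extensions of
  amenable groups by recurrent groupoids}, Invent. Math. \textbf{206}
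(2016), 837--867.

\bibitem[Kai05]{Kai}
V.~A. Kaimanovich, \emph{``M\"unchhausen trick'' and amenability of
  self-similar groups}, Internat. J. Algebra Comput. \textbf{15} (2005),
907--937.

\bibitem[Kas07]{Kas}
M.~Kassabov, \emph{Symmetric groups and expander graphs}, Invent. Math.
\textbf{170} (2007), 327--354.

\bibitem[LM97]{LM}
M.~Lyubich and Y.~Minsky, \emph{Laminations in holomorphic dynamics},
J. Differential Geom. \textbf{47} (1997), 17--94.

\bibitem[MNZ23]{MNZ}
N.~Matte~Bon, V.~Nekrashevych, and T.~Zheng, \emph{Liouville property
  for groups and conformal dimension}, arXiv:2305.14545.

\bibitem[Nek10]{N10}
V.~Nekrashevych, \emph{Free subgroups in groups acting on rooted trees},
Groups Geom. Dyn. \textbf{4} (2010), 847--862.

\bibitem[Nek26]{N26}
V.~Nekrashevych, \emph{Conformal dimension and self-similar groups},
arXiv:2610.19260.

\bibitem[Ore51]{Ore}
O.~Ore, \emph{Some remarks on commutators}, Proc. Amer. Math. Soc.
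\textbf{2} (1951), 307--314.

\bibitem[RSW06]{RSW}
E.~Rozenman, A.~Shalev, and A.~Wigderson, \emph{Iterative construction
  of Cayley expander graphs}, Theory Comput. \textbf{2} (2006), 91--120.

\bibitem[Sid00]{S00}
S.~Sidki, \emph{Automorphisms of one-rooted trees: growth, circuit
  structure, and acyclicity}, J. Math. Sci. \textbf{100} (2000),
1925--1943.

\bibitem[Sid04]{S04}
S.~Sidki, \emph{Finite automata of polynomial growth do not generate a
  free group}, Geom. Dedicata \textbf{108} (2004), 193--204.

\end{thebibliography}
\end{document}
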